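# Products of three projective lines have infinite Orlov spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Orlov spectrum of a triangulated category is the set of generation times of its strong generators. Orlov asked whether this set is bounded for the derived category of a smooth quasi-projective scheme. We show that the answer is negative: over any field, the Orlov spectrum of $(\mathbb P^1)^n$ is infinite for all $n\geq3$. The proof lifts generators from incidence algebras of posets, using the simplicial replacement of a diagram of projective modules. We first attach binary addresses to the terms of this replacement, and obtain a single finite poset to which all generators for all posets of length at most two can be lifted. This answers the question for large $n$. We then replace the addresses by line bundles to reach $n=3$.

**Contents.** 1. Introduction · 2. Preliminaries · 3. Lifting generators by strict chains · 4. Reduction to three factors · 5. Observations about other varieties

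## 1. Introduction

Strong generators of triangulated categories were introduced by Bondal and Van den Bergh [BV03]. The *generation time* of such a generator is the number of cones needed to build every object from it, when sums, summands and shifts are free. Rouquier [Rou08] defined the dimension of a category as its least generation time. Orlov [Orl09] proposed studying the set of all generation times, now called the *Orlov spectrum*, and raised the following problem.

**Question 1.1** (Orlov [Orl09]). Is the Orlov spectrum of $D^b(\operatorname{coh}X)$ bounded for every smooth quasi-projective scheme $X$?

Ballard, Favero and Katzarkov [BFK12] studied these spectra systematically and proposed a connection with rationality. The spectrum is $\{1,2\}$ for the projective line and $\{1,2,3,4\}$ for an elliptic curve, and it is finite for the singularity category of an isolated hypersurface singularity; see [Orl09, BFK12]. Large generation times occur for curves of large genus and for quivers of type $A_N$ with $N$ large [BFK12], but there the category varies. To our knowledge, no smooth projective variety with infinite Orlov spectrum was known.

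We answer Question 1.1 by transporting the generators of many categories into one. Write $\mathcal C\preceq\mathcal T$ if there is an exact functor $\mathcal T\to\mathcal C$ under which every generator of $\mathcal C$ is the image of a generator of $\mathcal T$, up to sums, summands and shifts (Definition 2.1). The generation time of such a lift is at least that of the original generator. The *length* of a poset is the dimension of its order complex.

**Theorem A** (see Theorem 3.6 and Corollary 3.7). *There is a finite poset $\Pi$ of length two for which the following hold over every field $\Bbbk$.*

1. *For every finite poset $Q$ of length at most two, $\operatorname{per}\Bbbk Q\preceq\operatorname{per}\Bbbk\Pi$.*
2. *For $n\geq|\Pi|$, the derived categories of $\Bbbk\Pi$, of the Boolean lattice of rank $n$, and of $(\mathbb P^1)^n$ have infinite Orlov spectrum.*

The idea comes from Chan and Xing [CX26]. They resolve injective modules over distance algebras by the simplicial replacement
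$$\bigoplus_{q_0<\cdots<q_n}P_{q_0}\qquad(n\geq0)$$
of a diagram of projectives, and exploit the fact that only the zeroth face involves the maps of the diagram. All other faces are identities on the summands.

We use this separation twice. First, it turns a homotopy commutative diagram into an exact functor. Second, it stores a whole diagram in three modules and five face maps, provided that the summands can be told apart. If $|Q|\leq2^r$, telling them apart takes only $O(r^2)$ further data. Thus $Q$ is encoded by a much smaller poset. That poset can be encoded in turn, and the process ends at $\Pi$.

The poset $\Pi$ is large. For posets of length one, the summands can instead be distinguished by line bundles, which gives a small example.

**Theorem B** (see Theorem 4.6). *Let $\Bbbk$ be a field and let $n\geq3$.*

1. *For every finite poset $Q$ of length at most one, $\operatorname{per}\Bbbk Q\preceq D^b(\operatorname{coh}(\mathbb P^1)^n)$.*
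2. *The Orlov spectrum of $D^b(\operatorname{coh}(\mathbb P^1)^n)$ is infinite.*

Several other ingredients are borrowed. Simplicial replacement goes back to Bousfield and Kan [BK72], and the lifting of $X\oplus X[1]$ from an idempotent completion is due to Thomason; see [Nee92, Tho97]. Neeman, Ranicki and Schofield [NRS04] realized finitely presented algebras as localizations of finite-dimensional ones. The work closest in method is OpenAI's counterexample to the finitistic dimension conjecture [OAI26]. It also uses idempotents that appear in a Verdier quotient, and it rectifies a diagram on three levels; Lemma 3.1 is the poset version of that rectification. Section 4 uses stability in the sense of King [Kin94], and its relation to universal localization [Sch85].

**Organization of the paper.** Section 2 collects facts on generation time and localization. Section 3 gives a criterion for lifting generators and proves Theorem A. Section 4 applies the same criterion to prove Theorem B. Section 5 records consequences for other varieties.

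**Conventions and notation.** Throughout, $\Bbbk$ is an arbitrary field, and posets are finite and non-empty. For a $\Bbbk$-algebra $A$, we write $D(A)$ for the unbounded derived category of right modules and $\operatorname{per}A$ for the subcategory of perfect complexes. A set of objects *generates* a triangulated category if no proper thick subcategory contains it. We denote the Kronecker algebra by $\Lambda$. Beilinson's theorem [Bei78] and the Künneth formula give
$$D^b(\operatorname{coh}(\mathbb P^1)^n)\simeq\operatorname{per}\Lambda^{\otimes n}.\tag{1.1}$$

## 2. Preliminaries

### 2.1. Generation time

Let $G$ be an object of a triangulated category $\mathcal T$. Let $\langle G\rangle_1$ consist of the summands of finite sums of shifts of $G$. Let $\langle G\rangle_{d+1}$ consist of the summands of objects $X$ lying in a triangle $X'\to X\to X''\to X'[1]$ with $X'\in\langle G\rangle_d$ and $X''\in\langle G\rangle_1$. The *generation time* of $G$ is
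$$t(G):=\inf\{d\geq0\mid\langle G\rangle_{d+1}=\mathcal T\},$$
and $G$ is a *strong generator* if $t(G)<\infty$. The *Orlov spectrum* is the set of finite values of $t$.

If $\mathcal T$ has one strong generator, then all its generators are strong. This is the case for $\operatorname{per}A$ when $A$ is finite-dimensional of finite global dimension, since $A/\operatorname{rad}A$ is then a strong generator.

**Definition 2.1.** Let $\mathcal T$ and $\mathcal C$ be triangulated categories, each having a generator. An exact functor $\rho\colon\mathcal T\to\mathcal C$ *lifts generators* if, for every generator $G$ of $\mathcal C$, there is a generator $\widetilde G$ of $\mathcal T$ with $\langle\rho\widetilde G\rangle_1=\langle G\rangle_1$. We write $\mathcal C\preceq\mathcal T$ if such a functor exists.

Such functors are closed under composition, so $\preceq$ is transitive.

**Lemma 2.2.** *In Definition 2.1, we have $t(G)\leq t(\widetilde G)$.*

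*Proof.* Suppose that $\mathcal T=\langle\widetilde G\rangle_{d+1}$. Then $\rho(\mathcal T)\subseteq\langle G\rangle_{d+1}$. For $X\in\mathcal C$, apply the definition to the generator $G\oplus X$. This gives $H\in\mathcal T$ with $X\in\langle\rho H\rangle_1\subseteq\langle G\rangle_{d+1}$. ∎

**Lemma 2.3.**

1. *If there are unital algebra homomorphisms $C\to A\to C$ whose composite is the identity, then $\operatorname{per}C\preceq\operatorname{per}A$.*
2. *Suppose that $\mathcal C$ and $\mathcal T$ have generators. If a fully faithful exact functor $\sigma\colon\mathcal C\to\mathcal T$ has a right adjoint $\rho$, then $\mathcal C\preceq\mathcal T$.*

*Proof.* (1) Take $\rho=-\otimes^{\mathbf L}_AC$ and $\widetilde G=G\otimes_C^{\mathbf L}A$.

(2) Let $G$ and $H$ be generators of $\mathcal C$ and $\mathcal T$. The cone $K$ of the counit $\sigma\rho H\to H$ satisfies $\rho K=0$. Hence $\sigma G\oplus K$ generates $\mathcal T$, and its image under $\rho$ is $G$. ∎

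### 2.2. Incidence algebras

The incidence algebra $\Bbbk Q$ of a poset $Q$ has basis $\{b_{qp}\mid p\leq q\}$, with $b_{rq}b_{qp}=b_{rp}$ and all other products zero. It has finite global dimension. Put $e_q:=b_{qq}$ and $P_q:=e_q\Bbbk Q$. Left multiplication by $b_{qp}$ gives a map $P_p\to P_q$, and these maps form a diagram
$$Y_Q\colon Q\longrightarrow\operatorname{proj}\Bbbk Q,\qquad q\longmapsto P_q.$$
A $\Bbbk Q$–$A$-bimodule $B$ is the same thing as a functor $q\mapsto e_qB$ from $Q$ to right $A$-modules. Under this identification, $Y_Q$ is the regular bimodule.

**Lemma 2.4.** *Suppose that $\mathcal T$ has a strong generator and that $\operatorname{per}\Bbbk Q\preceq\mathcal T$ for every poset $Q$ of length at most one. Then the Orlov spectrum of $\mathcal T$ is infinite.*

*Proof.* Let $Q$ be the fence $1<2>3<\cdots$ with $N$ elements. All orientations of a tree have derived equivalent path algebras [Hap88]. Hence $\operatorname{per}\Bbbk Q\simeq\operatorname{per}C$, where $C$ is the path algebra of the linearly oriented quiver of type $A_N$.

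Put $J:=\operatorname{rad}C$. By induction on $d$, the homology of each object of $\langle C/J\rangle_d$ is annihilated by $J^d$. Since $J^{N-1}\neq0$, the generator $C/J$ has generation time at least $N-1$. By Lemma 2.2, $\mathcal T$ has a generator with generation time at least $N-1$, and this time is finite. ∎

### 2.3. Localization at a bimodule

For a thick subcategory $\mathcal K\subseteq\operatorname{per}A$, let $\operatorname{Loc}\mathcal K$ be the smallest triangulated subcategory of $D(A)$ that contains $\mathcal K$ and is closed under coproducts.

**Theorem 2.5** (Neeman [Nee92, Sections 1–2]). *We have $\operatorname{Loc}\mathcal K\cap\operatorname{per}A=\mathcal K$. There is an exact functor $L\colon D(A)\to D(A)$ vanishing on $\mathcal K$, together with a natural map $X\to LX$ whose cone lies in $\operatorname{Loc}\mathcal K$, such that the induced functor $\operatorname{per}A/\mathcal K\to D(A)$ is fully faithful.*

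Let $A$ and $C$ be finite-dimensional algebras of finite global dimension, and let $F$ be a finite-dimensional $A$–$C$-bimodule. Whenever such a bimodule is given, we put
$$\rho:=-\otimes_A^{\mathbf L}F\colon D(A)\to D(C),\qquad\mathcal K:=\{X\in\operatorname{per}A\mid\rho X=0\}.$$
We take $L$ as in Theorem 2.5, and let $\mathcal L\subseteq D(A)$ be the thick subcategory generated by $LA$. Its objects are the summands of objects of $L(\operatorname{per}A)$. Idempotents split in $D(A)$, and hence in $\mathcal L$.

**Lemma 2.6.**

1. *There is a natural isomorphism $\rho\cong\rho L$.*
2. *For $X\in\mathcal L$, there is $X'\in\operatorname{per}A$ with $LX'\cong X\oplus X[1]$.*
3. *An object of $\mathcal L$ killed by $\rho$ is zero. A morphism of $\mathcal L$ inverted by $\rho$ is invertible.*
4. *If $X'\in\operatorname{per}A$ and $LX'$ generates $\mathcal L$, then $X'\oplus K$ generates $\operatorname{per}A$ for some $K\in\mathcal K$.*

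*Proof.* (1) The functor $\rho$ preserves coproducts, so it vanishes on $\operatorname{Loc}\mathcal K$.

(2) Write $X\oplus X_1\cong LX''$ with $X''$ perfect. The projection onto $X_1$ is an endomorphism of $LX''$ with cone $X\oplus X[1]$. By full faithfulness, this endomorphism comes from $\operatorname{per}A/\mathcal K$, and therefore so does its cone.

(3) If $\rho X=0$, then the object $X'$ of (2) lies in $\mathcal K$ by (1). Thus $LX'=0$ and $X=0$. For a morphism, apply this to its cone.

(4) Let $\mathcal S$ be the thick subcategory generated by $X'$ and $\mathcal K$. Then $\operatorname{Loc}\mathcal S$ contains $LX'$, hence $LA$, hence $A$. Theorem 2.5 gives $A\in\mathcal S$. Only finitely many objects of $\mathcal K$ are used in building $A$, and we take $K$ to be their sum. ∎

## 3. Lifting generators by strict chains

In this section $Q$ is a poset of length at most two. We write $q_*=(q_0<\cdots<q_n)$ for a strict chain, and $q_*^{\widehat i}$ for the chain with $q_i$ deleted. As in [CX26], a superscript $(q_*)$ labels a summand of a direct sum indexed by chains.

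### 3.1. The twisted simplicial replacement

**Lemma 3.1.** *Let $\Phi\colon Q\to D(A)$ be a functor. There is a complex $B$ of $\Bbbk Q$–$A$-bimodules such that the functor $w\mapsto e_wB$ from $Q$ to $D(A)$ is isomorphic to $\Phi$.*

*Proof.* Represent $\Phi(q)$ by a homotopically projective complex $(V_q,\delta)$, and represent $\Phi(p<q)$ by a chain map $f_{qp}$. For each chain $q_*=(q_0<q_1<q_2)$, choose a homotopy $h_{q_*}$ with
$$f_{q_2q_1}f_{q_1q_0}-f_{q_2q_0}=\delta h_{q_*}+h_{q_*}\delta.\tag{3.1}$$
For $w\in Q$, put
$$B(w):=\bigoplus_{q_0<\cdots<q_n\leq w}V_{q_0}^{(q_*)}[n].$$
Define $d=d_0+d_1+d_2$ on $B(w)$ by
$$\begin{aligned}
d_0\big(v^{(q_*)}\big)&=(-1)^n(\delta v)^{(q_*)},\\
d_1\big(v^{(q_*)}\big)&=(f_{q_1q_0}v)^{(q_*^{\widehat0})}+\sum_{i=1}^n(-1)^iv^{(q_*^{\widehat i})}&&(n\geq1),\\
d_2\big(v^{(q_*)}\big)&=-(h_{q_*}v)^{(q_2)}&&(n=2),
\end{aligned}$$
with $d_1$ and $d_2$ zero in the remaining cases.

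We have $d_0^2=0$ and $d_0d_1+d_1d_0=0$. For $n=2$,
$$d_1^2\big(v^{(q_*)}\big)=\big((f_{q_2q_1}f_{q_1q_0}-f_{q_2q_0})v\big)^{(q_2)},$$
so $d_1^2+d_0d_2+d_2d_0=0$ by (3.1). The other terms of $d^2$ vanish because $n\leq2$. Thus $B(w)$ is a complex. The inclusions $B(w)\subseteq B(w')$ for $w\leq w'$ make $B:=\bigoplus_wB(w)$ a complex of bimodules.

Let $j_w\colon V_w\to B(w)$ be the inclusion of the summand labelled $(w)$. The zeroth face and $d_2$ increase the initial member of a chain, and all other terms of $d$ preserve it. Filter $B(w)$ by the initial member, using a linear extension of $Q$. The piece belonging to $w$ is $V_w$. The piece belonging to $q<w$ is, up to shift, the tensor product of $V_q$ with the augmented chain complex of the order complex of $(q,w]$. This order complex is a cone with vertex $w$, so the piece is acyclic. Hence $j_w$ is a quasi-isomorphism.

Finally, for $w<w'$, the map $v\mapsto v^{(w<w')}$ is a homotopy between $j_{w'}f_{w'w}$ and $j_w$, viewed as maps into $B(w')$. So the maps $j_w$ form an isomorphism of functors to $D(A)$. ∎

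Both main theorems rest on the following criterion. We use the notation of subsection 2.3 with $C=\Bbbk Q$.

**Proposition 3.2.** *Suppose that there is a functor $\Phi\colon Q\to\mathcal L$ such that $\rho\Phi\cong Y_Q$ and the objects $\Phi(q)$ generate $\mathcal L$. Then $\rho\colon\operatorname{per}A\to\operatorname{per}\Bbbk Q$ lifts generators.*

*Proof.* Take $B$ as in Lemma 3.1 and put $\sigma:=-\otimes_{\Bbbk Q}^{\mathbf L}B$. Since $\sigma P_q\cong\Phi(q)$, this functor sends generators of $\operatorname{per}\Bbbk Q$ to generators of $\mathcal L$.

The isomorphism $\rho\Phi\cong Y_Q$ says that the complex of bimodules $B\otimes_A^{\mathbf L}F$ has homology only in degree zero, where it is the regular bimodule. Hence $\rho\sigma\cong\operatorname{id}$.

Let $G$ generate $\operatorname{per}\Bbbk Q$. By Lemma 2.6(2), there is $G'\in\operatorname{per}A$ with $LG'\cong\sigma G\oplus\sigma G[1]$. By Lemma 2.6(4), there is $K\in\mathcal K$ such that $\widetilde G:=G'\oplus K$ generates $\operatorname{per}A$. Then $\rho\widetilde G\cong G\oplus G[1]$ by Lemma 2.6(1). ∎

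### 3.2. Encoding a poset by addresses

Call a finite category $\mathcal A$ *acyclic* if it has no closed path of non-identity morphisms. Let $\operatorname{Ch}\mathcal A$ be the set of strings
$$x_0\to\cdots\to x_n\qquad(0\leq n\leq2)$$
of non-identity morphisms. The objects in a string are distinct. A *face* of a string is obtained by keeping a non-empty set of its objects and composing the morphisms between them. We write $s\leq s'$ if $s'$ is a face of $s$. This makes $\operatorname{Ch}\mathcal A$ a poset of length at most two.

There is a functor $\iota\colon\operatorname{Ch}\mathcal A\to\mathcal A$ sending a string to its initial object. It sends $s\leq s'$ to the composite, within $s$, from the initial object of $s$ to that of $s'$. For a poset $Q$, the elements of $\operatorname{Ch}Q$ are strict chains.

Put $[n]:=\{0,\dots,n\}$. For $r\geq1$, define a category $\mathcal A_r$ as follows.

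- An object is a pair $(n,\alpha)$, where $0\leq n\leq2$ and $\alpha$ is a partial function $[n]\times\{1,\dots,r\}\to\{0,1\}$ whose domain has at most two points.
- A morphism $(n,\alpha)\to(m,\beta)$ is a strictly increasing map $\theta\colon[m]\to[n]$ such that, whenever $\beta(j,t)$ is defined, $\alpha(\theta(j),t)$ is defined and equals $\beta(j,t)$.

A non-identity morphism lowers $n+|\operatorname{dom}\alpha|$, so $\mathcal A_r$ is acyclic. Put $\Pi_r:=\operatorname{Ch}\mathcal A_r$. The main result of this subsection is the following.

**Theorem 3.3.** *If $Q$ has length at most two and $|Q|\leq2^r$, then $\operatorname{per}\Bbbk Q\preceq\operatorname{per}\Bbbk\Pi_r$.*

Choose an injection $Q\to\{0,1\}^r$. The *address* of a chain $q_0<\cdots<q_n$ is the function sending $(j,t)$ to the $t$-th digit of $q_j$. Write $q_*\models\alpha$ if the address of $q_*$ extends $\alpha$. Define a functor $W\colon\mathcal A_r\to\operatorname{proj}\Bbbk Q$ by
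$$W(n,\alpha):=\bigoplus_{\substack{q_0<\cdots<q_n\\ q_*\models\alpha}}P_{q_0}^{(q_*)}.\tag{3.2}$$
A morphism $\theta$ sends the summand labelled $q_*$ to the summand labelled $q_*\theta:=(q_{\theta(0)}<\cdots<q_{\theta(m)})$, by the map $P_{q_0}\to P_{q_{\theta(0)}}$. The modules $W(n,\emptyset)$ thus form the simplicial replacement of $Y_Q$.

The functor $W\iota$ on $\Pi_r$ is a $\Bbbk\Pi_r$–$\Bbbk Q$-bimodule $F$. We apply subsection 2.3 to this bimodule, with $A=\Bbbk\Pi_r$, and recover $Y_Q$ inside $\mathcal L$. Lemma 3.4 passes from strings back to a category, and will be used for both $\mathcal A_r$ and $Q$. Between these two uses, Lemma 3.5 separates the summands in (3.2).

The first lemma rests on the familiar fact that a category is a localization of its subdivision; compare [dH08].

**Lemma 3.4.** *Let $\mathcal A$ be acyclic. Let $Z\colon\operatorname{Ch}\mathcal A\to\mathcal L$ and $U\colon\mathcal A\to D(\Bbbk Q)$ be functors with $\rho Z\cong U\iota$. Then there is a functor $V\colon\mathcal A\to\mathcal L$ with $Z\cong V\iota$ and $\rho V\cong U$.*

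*Proof.* If $s\leq s'$ have the same initial object, then $\iota(s\leq s')$ is an identity. Hence $Z(s\leq s')$ is invertible by Lemma 2.6(3). Put $V(x):=Z(x)$ and, for a non-identity morphism $f\colon x\to y$,
$$V(f):=Z(f\leq y)\,Z(f\leq x)^{-1}.\tag{3.3}$$
For every string $s$ having $f$ as a face, we then have
$$V(f)\,Z(s\leq x)=Z(s\leq y).\tag{3.4}$$

Apply (3.4) to the three edges of a string $s=(x\xrightarrow fy\xrightarrow gz)$. This gives
$$V(g)V(f)Z(s\leq x)=Z(s\leq z)=V(gf)Z(s\leq x).$$
Since $Z(s\leq x)$ is invertible, $V$ is a functor. By (3.4), the maps $Z(s\leq\iota s)$ form an isomorphism $Z\to V\iota$. By (3.3), the isomorphism $\rho Z\cong U\iota$ restricts to an isomorphism $\rho V\cong U$. ∎

**Lemma 3.5.** *Let $V\colon\mathcal A_r\to\mathcal L$ be a functor with $\rho V\cong W$. Then there is a functor $Z\colon\operatorname{Ch}Q\to\mathcal L$ with $\rho Z\cong Y_Q\iota$, such that every $V(n,\alpha)$ is a summand of a sum of values of $Z$.*

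*Proof.* Identify $\rho V$ with $W$, and put $V_n:=V(n,\emptyset)$. Suppose that $|\operatorname{dom}\alpha|\leq1$ and $u\notin\operatorname{dom}\alpha$. The natural map
$$V(n,\alpha\cup\{u\mapsto0\})\oplus V(n,\alpha\cup\{u\mapsto1\})\longrightarrow V(n,\alpha)\tag{3.5}$$
is inverted by $\rho$, by (3.2). It is therefore invertible by Lemma 2.6(3). In particular, every $V(n,\alpha)$ is a summand of $V_n$.

Taking $\alpha=\emptyset$ in (3.5) gives complementary idempotents $\varepsilon_u^0,\varepsilon_u^1$ of $V_n$. For $u\neq u'$, two applications of (3.5) give
$$V_n\cong\bigoplus_{a,b\in\{0,1\}}V(n,\{u\mapsto a,\ u'\mapsto b\}).$$
As $V$ is a functor, this isomorphism does not depend on whether $u$ or $u'$ is used first. Both $\varepsilon_u^a$ and $\varepsilon_{u'}^b$ are sums of projections for this decomposition, so they commute.

For a strictly increasing map $\theta\colon[m]\to[n]$, let $V_\theta\colon V_n\to V_m$ be the induced morphism. For each $a\in\{0,1\}$, its restriction to $V(n,\{(\theta(j),t)\mapsto a\})$ factors through $V(m,\{(j,t)\mapsto a\})$. Hence
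$$\varepsilon^a_{(j,t)}V_\theta=V_\theta\,\varepsilon^a_{(\theta(j),t)}.\tag{3.6}$$

For a function $\gamma\colon[n]\times\{1,\dots,r\}\to\{0,1\}$, put $\varepsilon_\gamma:=\prod_u\varepsilon_u^{\gamma(u)}$. These are orthogonal idempotents with sum $1$. If $\gamma$ is the address of a chain $q_*$, then $\rho(\varepsilon_\gamma)$ is the projection onto $P_{q_0}^{(q_*)}$, and we let $Z(q_*)$ be the image of $\varepsilon_\gamma$. Otherwise $\rho(\varepsilon_\gamma)=0$, and the image of $\varepsilon_\gamma$ is zero by Lemma 2.6(3). Thus
$$V_n=\bigoplus_{q_0<\cdots<q_n}Z(q_*).$$
By (3.6), $V_\theta$ maps $Z(q_*)$ into $Z(q_*\theta)$. These restrictions make $Z$ a functor on $\operatorname{Ch}Q$, and the definition of $W$ gives $\rho Z\cong Y_Q\iota$. ∎

*Proof of Theorem 3.3.* The values of $LY_{\Pi_r}\colon\Pi_r\to\mathcal L$ have direct sum $LA$, so they generate $\mathcal L$. By Lemma 2.6(1), we have $\rho LY_{\Pi_r}\cong W\iota$.

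Lemma 3.4 gives $V\colon\mathcal A_r\to\mathcal L$ with $\rho V\cong W$. Lemma 3.5 then gives $Z\colon\operatorname{Ch}Q\to\mathcal L$ with $\rho Z\cong Y_Q\iota$. A second application of Lemma 3.4 gives $\Phi\colon Q\to\mathcal L$ with $\rho\Phi\cong Y_Q$.

At each step, the values of the old functor are summands of sums of values of the new one. So the objects $\Phi(q)$ generate $\mathcal L$, and Proposition 3.2 applies. ∎

### 3.3. A universal poset

Since $\Pi_r$ has length two, Theorem 3.3 can be applied to $\Pi_r$ itself.

**Theorem 3.6.** *Put $\Pi:=\Pi_{24}$. Then $\operatorname{per}\Bbbk Q\preceq\operatorname{per}\Bbbk\Pi$ for every poset $Q$ of length at most two.*

*Proof.* A set with $p$ elements carries $1+2p+4\binom p2=2p^2+1$ partial functions to $\{0,1\}$ with at most two points in their domain. Taking $p=r,2r,3r$ shows that $\mathcal A_r$ has $28r^2+3$ objects.

A morphism out of a given object involves at most seven choices of $\theta$ and then at most four choices of $\beta$. So each object is the source of at most $27$ non-identity morphisms, and
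$$|\Pi_r|\leq(1+27+27^2)(28r^2+3)=757(28r^2+3).$$
For $r=25$ this bound is $13{,}249{,}771<2^{24}$. For $r\geq25$ it less than doubles when $r$ increases by one. Hence $|\Pi_r|\leq2^{r-1}$ for all $r\geq25$.

Choose $r\geq24$ with $|Q|\leq2^r$. Theorem 3.3 gives
$$\operatorname{per}\Bbbk Q\preceq\operatorname{per}\Bbbk\Pi_r\preceq\operatorname{per}\Bbbk\Pi_{r-1}\preceq\cdots\preceq\operatorname{per}\Bbbk\Pi_{24}.\qquad∎$$

**Corollary 3.7.** *Let $n\geq|\Pi|$, and let $\mathbb B_n$ be the Boolean lattice of rank $n$. Then*
$$\operatorname{per}\Bbbk\Pi\preceq\operatorname{per}\Bbbk\mathbb B_n\preceq D^b(\operatorname{coh}(\mathbb P^1)^n),$$
*and all three categories have infinite Orlov spectrum.*

*Proof.* Sending an element to its principal order ideal embeds $\Pi$ as a full subposet of $\mathbb B_n$. Thus $\Bbbk\Pi=e(\Bbbk\mathbb B_n)e$ for an idempotent $e$. The functor $-\otimes^{\mathbf L}_{\Bbbk\Pi}e\Bbbk\mathbb B_n$ is fully faithful. Its right adjoint $X\mapsto Xe$ preserves perfect complexes, because $\Bbbk\Pi$ has finite global dimension. Lemma 2.3(2) gives the first relation.

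Including one arrow of the Kronecker quiver, and then killing the other, gives homomorphisms $\Bbbk\mathbb B_1\to\Lambda\to\Bbbk\mathbb B_1$ with composite the identity. Their $n$-th tensor powers give the second relation, by Lemma 2.3(1) and (1.1).

The last assertion follows from Theorem 3.6 and Lemma 2.4. ∎

## 4. Reduction to three factors

In this section $A:=\Lambda^{\otimes3}$. We write $e_-$ and $e_+$ for the idempotents at the unique source and the unique sink of its quiver. Let $Q$ be a poset of length at most one with $N$ elements. Label its elements $1,\dots,N$ by a linear extension, and write $<_Q$ for its partial order.

### 4.1. Line bundles on a hyperbola

For $a\geq1$, let $M_a$ be the left $\Lambda$-module
$$\Bbbk[x]_{\deg<a}\rightrightarrows\Bbbk[x]_{\deg\leq a},$$
where the two arrows act by $1$ and $x$. It corresponds to $\mathcal O(a)$ on $\mathbb P^1$, so $\operatorname{Ext}^i_\Lambda(M_a,M_b)\cong H^i(\mathbb P^1,\mathcal O(b-a))$. Put $M_{a,b,c}:=M_a\otimes M_b\otimes M_c$.

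Let $m:=2^N$. For $1\leq q\leq N$, define
$$a_q:=m+2^{N+1-q},\qquad b_q:=2m+2^q(m+1),\qquad E_q:=M_{a_q,\,b_q,\,b_q+1}.$$
We have $(a_q-m)(b_q-2m)=2m(m+1)$, or equivalently $a_qb_q=m(2a_q+b_q+2)$. Therefore
$$\frac{\dim e_+E_q}{\dim e_-E_q}=\frac{(a_q+1)(b_q+2)}{a_qb_q}=\frac{m+1}{m}\qquad\text{for all }q.\tag{4.1}$$

**Example 4.1.** For $N=3$, the modules $E_q$ correspond to $\mathcal O(16,34,35)$, $\mathcal O(12,52,53)$ and $\mathcal O(10,88,89)$. The common ratio is $9/8$.

**Lemma 4.2.** *We have $\operatorname{End}_A(E_q)=\Bbbk$, and $\operatorname{Hom}_A(E_p,E_q)=0$ for $p\neq q$. Moreover, $\operatorname{Ext}^1_A(E_p,E_q)\neq0$ if and only if $p<q$ as integers.*

*Proof.* If $p<q$, then $a_q-a_p\leq-2$ and $b_q-b_p\geq2$. By the Künneth formula, $\operatorname{Ext}_A^*(E_p,E_q)$ is non-zero and concentrated in degree one, while $\operatorname{Ext}_A^*(E_q,E_p)$ is concentrated in degree two. The same formula gives $\operatorname{Ext}_A^*(E_q,E_q)=\Bbbk$. ∎

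This is where the third factor is needed. With two factors there would be extensions in both directions.

**Lemma 4.3.** *Every proper non-zero submodule $E'\subset E_q$ satisfies*
$$m\dim e_+E'>(m+1)\dim e_-E'.$$

*Proof.* Write $E_q=M_{a,b,c}$. All arrows act injectively, so $e_+E'\neq0$. We may therefore assume that $e_-E'\neq0$. Since $e_-E_q$ generates $E_q$, the subspace $e_-E'\subset e_-E_q$ is proper.

View $e_-E'$ as a space of polynomials in three variables, and fix a monomial order. The exponents of its leading monomials form a non-empty proper subset
$$\Omega\subset\{0,\dots,a-1\}\times\{0,\dots,b-1\}\times\{0,\dots,c-1\}$$
with $|\Omega|=\dim e_-E'$. Multiplying by square-free monomials gives $\dim e_+E'\geq|\Omega+\{0,1\}^3|$.

We form $\Omega+\{0,1\}^3$ one coordinate at a time. Adding $\{0,1\}$ in the first coordinate adds at least one point to each line in that direction that meets the set. So the cardinality is multiplied by at least $(a+1)/a$, and by strictly more if some such line is only partly filled. The same holds for the other coordinates.

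Since $\Omega$ is non-empty and proper, it has a partly filled line in some direction. Starting with that direction, we get
$$|\Omega+\{0,1\}^3|>\frac{(a+1)(b+1)(c+1)}{abc}\,|\Omega|.$$
The claim follows from (4.1). ∎

**Lemma 4.4.** *There are $\ell\geq1$ and a matrix $\tau$ of size $\ell m\times\ell(m+1)$, with entries in $e_+Ae_-$, such that*
$$\tau\colon(e_-E_q)^{\ell(m+1)}\longrightarrow(e_+E_q)^{\ell m}$$
*is bijective for every $q$.*

*Proof.* For $M_a$, consider the map
$$(\Bbbk[x]_{\deg<a})^{a+1}\longrightarrow(\Bbbk[x]_{\deg\leq a})^a,\qquad(f_0,\dots,f_a)\longmapsto(f_j-xf_{j-1})_{1\leq j\leq a}.$$
An element of its kernel satisfies $f_j=x^jf_0$ for all $j$. Since $\deg f_a<a$, it is zero. The two spaces have the same dimension, so the map is bijective.

The tensor product of three such matrices has entries in $e_+Ae_-$ and is bijective on a given $E_q$. By (4.1), its size is $\ell_qm\times\ell_q(m+1)$ for some integer $\ell_q$. Passing to block diagonal sums, we may take all $\ell_q$ equal to one integer $\ell$.

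The determinant of the action on $E_q$ is thus a non-zero polynomial on the affine space of matrices of this size. The product of these $N$ polynomials is non-zero at a point defined over some finite extension $\Bbbk'/\Bbbk$. Choosing a $\Bbbk$-basis of $\Bbbk'$ turns this point into a matrix over $\Bbbk$ as required, with $\ell$ replaced by $\ell[\Bbbk':\Bbbk]$. ∎

### 4.2. Construction of the idempotents

For $p<_Qq$, choose $0\neq\xi_{pq}\in\operatorname{Ext}_A^1(E_p,E_q)$, which is possible by Lemma 4.2. For each $p$, let
$$0\longrightarrow\bigoplus_{q>_Qp}E_q\longrightarrow T_p\longrightarrow E_p\longrightarrow0\tag{4.2}$$
be the extension with components $\xi_{pq}$.

If $p<_Qq$, then $q$ is maximal, so $T_q=E_q\subset T_p$. These inclusions make $F:=\bigopl_pT_p$ an $A$–$\Bbbk Q$-bimodule, with $Fe_p=T_p$ and with $b_{qp}$ acting as the inclusion $T_q\to T_p$. We apply subsection 2.3 to $F$.

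Put $\Gamma:=\operatorname{End}_{D(A)}(LA)$. Applying $L$ to left multiplications gives a homomorphism $A\to\Gamma$. Let $T$ be one of the modules $T_p$ or $E_p$. By (4.2), the functor $-\otimes^{\mathbf L}_AT$ kills $\mathcal K$, and hence $\operatorname{Loc}\mathcal K$. Thus $T\cong LA\otimes_A^{\mathbf L}T$ naturally. This extends the $A$-action on these modules to a $\Gamma$-action, and all $A$-linear maps between them are $\Gamma$-linear.

A matrix over $\Gamma$ represents a morphism between summands of sums of copies of $LA$. Its image under $\rho$ is its action on $F$. So (4.2), the five lemma and Lemma 2.6(3) give:
$$\text{such a morphism is invertible if it acts bijectively on every }E_q.\tag{4.3}$$
In particular, $\tau$ has an inverse $\tau'$ with entries in $e_-\Gamma e_+$. Let $R\subseteq\Gamma$ be the subalgebra generated by the image of $A$ and the entries of $\tau'$.

**Proposition 4.5.** *The algebra $R$ is finite-dimensional, and its action on the modules $E_q$ induces an isomorphism*
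$$R/\operatorname{rad}R\cong\prod_q\operatorname{End}_\Bbbk(E_q).$$

*Proof.* Let $I$ be the annihilator of $\bigoplus_qE_q$ in $R$. We identify $R/I$, show that the powers of $I$ stabilize, and then show that they stabilize at zero.

An $R$-submodule $E'\subseteq E_q$ is preserved by both $\tau$ and $\tau'$. Hence $m\dim e_+E'=(m+1)\dim e_-E'$, and Lemma 4.3 shows that $E_q$ is simple over $R$. By Lemma 4.2 and the density theorem,
$$R/I\cong\prod_q\operatorname{End}_\Bbbk(E_q).$$
An $A$-linear map between $R$-modules commutes with $\tau$, and therefore with $\tau'$. It is thus $R$-linear. Consequently $\operatorname{Ext}_R^1(E_p,E_q)$ embeds in $\operatorname{Ext}_A^1(E_p,E_q)$.

Next, every left ideal $J\subseteq R$ of finite codimension is finitely generated. To see this, write $R=J\oplus U$ as vector spaces, with projection $\pi$ onto $U$. Let $J'\subseteq J$ be the left ideal generated by $1-\pi(1)$ and the elements $yu-\pi(yu)$. Here $y$ runs over a finite set of algebra generators of $R$, and $u$ runs over a basis of $U$. Then $J'+U$ is a left ideal containing $1$, so $J'=J$.

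By induction, every power $I^j$ has finite codimension and is finitely generated as a left ideal. Indeed, if this holds for $I^j$, then $I^j/I^{j+1}$ is a finitely generated module over $R/I$.

The algebra $R/I^{N+1}$ is therefore finite-dimensional and split, with radical $I/I^{N+1}$ and simple modules $E_1,\dots,E_N$. By Lemma 4.2 and the embedding of Ext groups above, its quiver has $N$ vertices and no oriented cycles. So the $N$-th power of its radical vanishes; that is, $I^N=I^{N+1}$.

Let $v$ be a finite column of generators of the left ideal $I^N$. Since $I^N=I\cdot I^N$, there is a square matrix $c$ over $I$ with $(1-c)v=0$. The matrix $1-c$ acts as the identity on every $E_q$, so it is invertible over $\Gamma$ by (4.3). Hence $v=0$ and $I^N=0$. Thus $R$ is finite-dimensional with radical $I$. ∎

### 4.3. Lifting to the threefold

**Theorem 4.6.** *Let $n\geq3$. Then $\operatorname{per}\Bbbk Q\preceq D^b(\operatorname{coh}(\mathbb P^1)^n)$ for every poset $Q$ of length at most one. In particular, the Orlov spectrum of $(\mathbb P^1)^n$ is infinite.*

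*Proof.* We verify the hypotheses of Proposition 3.2 for $F$. By Proposition 4.5, there are primitive idempotents $\varepsilon_q\in R$ with $\dim\varepsilon_qE_p=\delta_{pq}$, and every primitive idempotent of $R$ is conjugate to one of them. Let $\Phi(q)\in\mathcal L$ be the image of $\varepsilon_q$ on $LA$. Then $LA$ is a sum of copies of the objects $\Phi(q)$, so these generate $\mathcal L$.

We have $\rho\Phi(q)\cong\varepsilon_qF$. By (4.2), the space $\varepsilon_qT_p$ has dimension one if $p\leq_Qq$, and is zero otherwise. For $p<_Qq$, the inclusion $T_q\subset T_p$ identifies $\varepsilon_qT_q$ with $\varepsilon_qT_p$. Choosing $0\neq v_q\in\varepsilon_qT_q$, we obtain isomorphisms
$$P_q\xrightarrow{\ \sim\ }\varepsilon_qF,\qquad e_q\longmapsto v_q.\tag{4.4}$$

Let $p<_Qq$. Divide $T_p$ by the submodules $E_{q'}$ with $q'>_Qp$ and $q'\neq q$. The quotient is an extension of the simple $R$-module $E_p$ by the simple $R$-module $E_q$. It does not split, because $\xi_{pq}\neq0$. It is therefore generated by the class of $v_p$, which has non-zero image in $E_p$.

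As $\varepsilon_q$ kills the submodules we divided by, there is $\alpha_{qp}\in\varepsilon_qR\varepsilon_p$ with
$$\alpha_{qp}v_p=v_qb_{qp}\qquad\text{in }T_p.\tag{4.5}$$
Put $\Phi(p<_Qq):=\alpha_{qp}$. This defines a functor, since $Q$ has no composable strict inequalities. By (4.5), the maps (4.4) form an isomorphism $Y_Q\cong\rho\Phi$. Proposition 3.2 and (1.1) prove the first assertion for $n=3$.

For $n>3$, pullback along the projection to $(\mathbb P^1)^3$ is fully faithful and has a right adjoint, so Lemma 2.3(2) applies. The second assertion follows from Lemma 2.4. ∎

## 5. Observations about other varieties

Theorem 4.6 also gives examples among singular varieties, and in every birational class of large dimension.

**Corollary 5.1.** *Assume that $\Bbbk$ is algebraically closed, and put $X:=(\mathbb P^1)^3$.*

1. *For every quasi-projective variety $Y$, possibly singular, $D^b(\operatorname{coh}(X\times Y))$ has infinite Orlov spectrum.*
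2. *Every smooth projective variety of dimension at least eight is birational to a smooth projective variety with infinite Orlov spectrum.*

*Proof.* The bounded derived category of a separated scheme of finite type over a perfect field has a strong generator [Rou08]. By Lemma 2.2, it suffices to show that $D^b(\operatorname{coh}X)\preceq\mathcal T$ for the category $\mathcal T$ in question.

(1) Let $U=\operatorname{Spec}S$ be a non-empty smooth affine open subset of $Y$. Restriction to $X\times U$ is a Verdier quotient functor. It lifts generators, because any preimage of a generator, together with finitely many objects of the kernel, generates the source. Moreover,
$$D^b(\operatorname{coh}(X\times U))\simeq\operatorname{per}(\Lambda^{\otimes3}\otimes S).$$
A closed point of $U$ gives a retraction $\Lambda^{\otimes3}\otimes S\to\Lambda^{\otimes3}$, so Lemma 2.3(1) applies.

(2) Blow up a point. The exceptional divisor contains $\mathbb P^7$, and hence contains $X$ by the Segre embedding. Blow up this copy of $X$. By Orlov's blow-up formula [Orl92], $D^b(\operatorname{coh}X)$ is an admissible subcategory of the resulting derived category, so Lemma 2.3(2) applies. ∎

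**Remark 5.2.** These arguments do not decide boundedness for curves of higher genus, for surfaces, or for projective spaces. Nor do they address Orlov's further question in [Orl09], whether the spectrum is always an interval of integers.
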